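\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Complexity of Unconstrained $L_2$-$L_p$ Minimization\\ for Every Incoherent Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimization of $\|Ax-b\|_2^2+\lambda\|x\|_p^p$, with $\lambda>0$ and $p\in[0,1)$, when the matrix $A\in R^{m\times n}$ is prescribed and only $b$ varies. The known hardness proofs construct their own matrices, so they leave open whether a good sensing matrix makes the problem tractable. We show that it does not. The problem is NP-hard, under zero-error randomized reductions, for \emph{every} family of matrices with $n\ge(1+\gamma)m$ normalized columns and coherence at most $n^{-\epsilon}$. With the same redundancy, it is strongly NP-hard for every family with the restricted isometry property of order $m^{0.999}$ and a small constant. This covers Gaussian matrices, random partial Fourier matrices and the union of the spike and Walsh bases. It includes best subset selection, and it allows unlimited preprocessing of $A$. The proofs rest on a geometric fact: after scaling, every pattern of polynomial size occurs approximately among the partial correlations of the columns of such a matrix.
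\end{abstract}

\noindent{\bf Keywords.} Nonconvex optimization, NP-hardness, variable selection, coherence, restricted isometry property, bridge estimator.

\section{Introduction}

This paper concerns the $L_2$-$L_p$ problem
\begin{equation}\label{pp}
\mbox{Minimize}_x\quad f_p(x):=\|Ax-b\|_2^2+\lambda\|x\|_p^p,
\end{equation}
where $A=(a_1,\ldots,a_n)\in R^{m\times n}$, $b\in R^m$, $\lambda>0$ and $0\le p<1$. For $p=0$ the penalty counts the nonzero entries of $x$, and (\ref{pp}) is the penalized form of best subset selection. For $0<p<1$ a global minimizer is known as a bridge estimator \cite{Frank}, and the penalty serves as a nonconvex alternative to the $L_1$ norm in sparse recovery \cite{Chartrand}.

Chen, Ge, Wang and Ye \cite{CGWY} proved that (\ref{pp}) is strongly NP-hard, after hardness results for the constrained versions in \cite{Natarajan,Ge}. Much more is now known about the worst case. There are inapproximability results for variable selection \cite{FKT} and for general concave penalties \cite{CYW}, and lower bounds in terms of coherence \cite{Civril} and of restricted condition numbers \cite{ZWJ,GVV,LMW}.

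In all of these results the reduction chooses the matrix, or its distribution. In applications the matrix is chosen by the user, or is a standard dictionary, and the data arrive as $b$. The matrix is typically under-determined,
\begin{equation}\label{red}
n\ge(1+\gamma)m\quad\mbox{for a constant }\gamma\in(0,1],
\end{equation}
and it is selected to have one of two properties. The first is \emph{incoherence} \cite{DH,Tropp04}:
\begin{equation}\label{coh}
|(A^TA-I)_{ij}|\le n^{-\epsilon}\quad\mbox{for all }i,j,\mbox{ with a constant }\epsilon\in(0,1].
\end{equation}
The second is the \emph{restricted isometry property} of order $k$ \cite{CT}:
\begin{equation}\label{rip}
(1-\delta)\|x\|^2\le\|Ax\|^2\le(1+\delta)\|x\|^2\quad\mbox{whenever }\|x\|_0\le k.
\end{equation}
One may therefore hope that some such matrix, random or algebraic, admits an efficient algorithm that finds a global minimizer for every $b$. As far as we know, the published results do not exclude this even for the union of the spike and Walsh bases.

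We show that there is no such matrix, unless all of NP is easy. Given \emph{any} $A$ satisfying (\ref{red}) and (\ref{coh}), and any graph whose size is a small power of $n$, we construct a vector $b$ for which the optimal value of (\ref{pp}) reveals the independence number of the graph. No assumption is made on the spectral norm, the sparsity or the origin of $A$. The same conclusion holds for any $A$ satisfying (\ref{red}) and (\ref{rip}) with $k=\lceil m^{0.999}\rceil$ and a small constant $\delta$. In that case $b$ has polynomially bounded entries, so the hardness is strong.

The idea is to put a set $P$ of columns into $b$ with very large coefficients. Every minimizer must then pay for them, and the other columns act only through their components orthogonal to these columns. We prove that, by the choice of $P$ alone, the inner products among some of these components can be made to follow any prescribed pattern.

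Hardness for one specially built matrix with preprocessing goes back to Bruck and Naor \cite{BN} for linear codes. The nearest precedent we know for a statement about every structure in a class is the hardness of inference on all graph families of unbounded treewidth \cite{CSH}. Our use of $P$ resembles the mediator gadgets of \cite{OT}, although here the interactions of the mediators cannot be chosen. Other borrowed tools are credited where they are used.

Section 2 proves the geometric statement. Section 3 derives NP-hardness under (\ref{coh}) and then strong NP-hardness under (\ref{rip}). Section 4 applies the results to standard matrices and discusses their limits.

Throughout, $\|\cdot\|$ is the Euclidean or the spectral norm, and $|z|^0$ is $0$ for $z=0$ and $1$ otherwise. For a set $S$ of indices, $\Pi_S$ is the orthogonal projector onto the span of $\{a_j:j\in S\}$, and $a_j^S=(I-\Pi_S)a_j$. The parameters $p,\lambda,\epsilon,\gamma$ are fixed rationals, and implied constants may depend on them. The matrix $A$ is rational and its dimensions are sufficiently large. The projectors $\Pi_S$ are computed exactly. Fractional powers and spectral projectors are computed to polynomially many bits, which the slack in our estimates permits.

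\section{Choosing columns for prescribed correlations}

The next theorem is the core of the paper. Part (1) produces the pattern. Parts (2) and (3) will let us control all the other columns when we minimize (\ref{pp}).

\begin{theorem}\label{thm:geo}
There is $c=c(\epsilon)\in(0,\epsilon]$ with the following property. Let $A$ satisfy (\ref{red}) and (\ref{coh}), with $\|a_j\|\le1$ for all $j$. Let $J$ be a rational symmetric $t\times t$ matrix with entries in $[-1,1]$, where $t\le n^c$. In expected polynomial time one can find a set $P$, sets $V_0\subseteq\cdots\subseteq V_H$ with $V_0\subseteq P$ and $H\ge n^c$, distinct indices $i_1,\ldots,i_t\notin P\cup V_H$, and a number $w\in[n^{-1},n^{-c}]$ such that:
\begin{description}
\item{(1)} $|\ip{a_{i_r}^P}{a_{i_s}^P}-wJ_{rs}|\le wn^{-c}$ for all $r\ne s$.
\item{(2)} $P$ can be ordered so that the projection of each of its columns onto the span of the preceding ones has norm at most $1/4$.
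\item{(3)} $\|\Pi_{V_q\cup P}\,a_j\|\le n^{-c}$ whenever $0\le q<H$ and $j\notin V_{q+1}\cup P$.
\end{description}
\end{theorem}

We need three lemmas. The first collects known facts about random subsets. Its part (a) is the usual bound for Nystr\"om sampling; see, e.g., \cite{AM}.

\begin{lemma}\label{lem:sample}
Let $v_1,\ldots,v_N\in R^m$ have norm at most $1$, where $m,N\le n$. Let $Q$ contain each $i$ independently with probability $\pi_i$. In (b) and (c) assume that $\|\sum_iv_iv_i^T\|\le\Lambda$ and $\pi_i\le\xi^2/\Lambda$, where $\xi\le1\le\Lambda$. For an absolute constant $C\ge1$, each statement below holds with probability at least $1-n^{-4}$.
\begin{description}
\item{(a)} If all $\pi_i$ equal $\pi$, then $\sum_{i=1}^N\ip{x}{v_i}^2\le C\pi^{-1}\log n$ for every unit vector $x$ orthogonal to $\{v_i:i\in Q\}$.
\item{(b)} If the Gram matrix of $v_1,\ldots,v_N$ is entrywise within $\xi$ of $I$, then the Gram matrix of $\{v_i:i\in Q\}$ is within $C\xi\log n$ of $I$ in norm.
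\item{(c)} If $x$ is fixed, $\|x\|\le1$ and $|\ip{x}{v_i}|\le\xi$ for all $i$, then $\sum_{i\in Q}\ip{x}{v_i}^2\le C\xi^2\log n$.
\end{description}
\end{lemma}
\begin{proof}
(a) Put $\Sigma=\sum_iv_iv_i^T$, $L=C\pi^{-1}\log n$ and $\tilde v_i=(\Sigma+LI)^{-1/2}v_i$. The independent centered matrices $(1_{i\in Q}/\pi-1)\tilde v_i\tilde v_i^T$ have norms, and total variance, at most $1/(\pi L)$. By the matrix Bernstein inequality \cite{Tropp12}, their sum has norm at most $1/2$ with the stated probability. For $x$ as in (a) this gives $x^T\Sigma x\le\frac12(x^T\Sigma x+L)$.

(b) Enlarging $Q$, we may assume that all $\pi_i$ equal $\pi=\xi^2/\Lambda$. Tropp \cite[Theorem 1.1]{Tropp08} proved that a symmetric matrix $B$ of order at most $n$ with zero diagonal satisfies
\[
(\E\|B_{QQ}\|^q)^{1/q}=O\Big(q\max_{i,j}|B_{ij}|+\sqrt{\pi q}\,\max_j\|Be_j\|+\pi\|B\|\Big)\qquad(q\ge2\log n).
\]
For the off-diagonal part of the Gram matrix we have $\|Be_j\|\le\sqrt\Lambda$ and $\|B\|\le\Lambda$. Take $q=4\log n$ and use Markov's inequality.

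(c) The terms are independent and lie in $[0,\xi^2]$, and their sum has mean at most $\xi^2$. Apply the Chernoff bound.
\end{proof}

Consider a family $(v_i)_{i\in U}$ of $N$ vectors, each of which is zero or satisfies $\frac12\le\|v_i\|^2\le2$. Write $\hat v_i=v_i/\|v_i\|$, with $\hat v_i=0$ if $v_i=0$. Let $i,j,l$ be independent and uniform on $U$. Given $D,\theta>0$, put
\[
W_{ij}=D\ip{v_i}{v_j}^2\,1\{|\ip{v_i}{v_j}|\le\theta\},\qquad \psi_{ij}=\E_l\,W_{il}W_{jl}.
\]
We call the family \emph{$(D,\theta,\beta)$-spread} if
\begin{equation}\label{spread}
\|\E_i\,v_iv_i^T\|\le1/D\qquad\mbox{and}\qquad\E_{i,j}W_{ij}\ge\beta.
\end{equation}
Thus $D$ is an effective dimension, and the inner products of size at most $\theta$ carry a share of the correlation measured by $\beta$. The first condition gives $\|\E_i\,\hat v_i\hat v_i^T\|\le2/D$ and $D\le2N$.

A pair $(i,j)$ is \emph{linked} if $\psi_{ij}\ge D\theta^{2.1}$. The family is \emph{clustered} if
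\[
\E_{i,j}\big[\psi_{ij}\,1\{(i,j)\mbox{ is not linked}\}\big]\le\beta^3.
\]
The next two lemmas treat the two cases. In both, $\beta$ is below a small absolute constant. If the family is not clustered, projecting out a random subset moves correlation to a smaller scale.

\begin{lemma}\label{lem:spread}
Let $(v_i)$ be $(D,\theta,\beta)$-spread and not clustered, with $\theta\le\beta^{200}$. Let $Q$ contain each $l$ with $v_l\ne0$ independently with probability $\pi=\beta^4D/N$. Let $\Pi$ project onto the span of $\{v_l:l\in Q\}$. With probability at least $\beta^7/800$, the vectors $v_i'=(I-\Pi)v_i$ satisfy (\ref{spread}) with parameters $(D,\theta^{1.02},\beta^8)$.
\end{lemma}
\begin{proof}
Projection preserves the first condition in (\ref{spread}). Put $\vartheta=\theta^{1.05}$, $B=\sum_{l\in Q}\hat v_l\hat v_l^T$ and $Z_{ij}=v_i^T(I-B)v_j$. Let $\Gamma$ be the Gram matrix of $\{\hat v_l:l\in Q\}$. It has the same nonzero eigenvalues as $B$, so $\|\Pi-B\|_F\le\|\Gamma-I\|_F$. Hence
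\begin{equation}\label{err}
\E_Q\E_{i,j}\big(\ip{v_i'}{v_j'}-Z_{ij}\big)^2\le D^{-2}\,\E_Q\|\Gamma-I\|_F^2\le D^{-2}(\pi N)^2\cdot\frac2D=\frac{2\beta^8}{D}.
\end{equation}

Fix a pair $(i,j)$ that is not linked. Then $Z_{ij}=\ip{v_i}{v_j}-\sum_{l\in Q}z_l$, where $z_l=\ip{v_i}{\hat v_l}\ip{v_j}{\hat v_l}$. If $W_{il}W_{jl}>0$, then $|z_l|\le2\theta^2\le\vartheta$ and $z_l^2\ge W_{il}W_{jl}/(4D^2)$. For $|u|\le1$ and $\pi\le\frac12$ we have $|1-\pi+\pi e^{\mathrm{i}u}|\le e^{-\pi u^2/6}$. Therefore
\[
|\E_Qe^{\mathrm{i}Z_{ij}/\vartheta}|\le\exp\Big(-\frac{\beta^4\psi_{ij}}{24D\vartheta^2}\Big)\le1-\frac{\beta^4\psi_{ij}}{48D\vartheta^2},
\]
where the last step uses $\psi_{ij}<D\vartheta^2$. Since $1-\cos u\le2\min(u^2,1)$, it follows that $\E_Q\min(Z_{ij}^2,\vartheta^2)\ge\beta^4\psi_{ij}/(96D)$.

Let $Y=D\,\E_{i,j}\min(\ip{v_i'}{v_j'}^2,\vartheta^2)$. We have $\min(Z^2,\vartheta^2)\le2\min(X^2,\vartheta^2)+2(X-Z)^2$ for all reals $X,Z$. As the family is not clustered, (\ref{err}) gives
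\[
\E_QY\ge\beta^7/192-2\beta^8\ge\beta^7/200.
\]
Also $Y\le D\,\E_{i,j}\ip{v_i'}{v_j'}^2\le2$. So $Y\ge\beta^7/400$ with probability at least $\beta^7/800$. By Markov's inequality, the pairs with $|\ip{v_i'}{v_j'}|>\theta^{1.02}$ contribute at most $2\theta^{0.06}\le2\beta^{12}$ to $Y$. The other pairs then contribute at least $\beta^8$.
\end{proof}

If the family is clustered, projecting out a biased random subset creates any pattern we wish.

\begin{lemma}\label{lem:wire}
Let $(v_i)$ be $(D,\theta,\beta)$-spread and clustered, with $\theta\le\beta^{100}$. Let $J$ be symmetric of order $t\le\beta^{-1/10}$ with entries in $[-1,1]$, and put $w=\theta^{0.6}/5$. One can efficiently draw $i_1,\ldots,i_t$ independently from a distribution with atoms at most $\theta$, and then a set $Q$ with independent inclusions of probability at most $\theta^{0.49}D/N$, using only indices of nonzero vectors, so that the following holds with probability at least $0.9$. The $i_r$ are distinct and lie outside $Q$. Moreover, if the Gram matrix $\Gamma$ of $\{\hat v_l:l\in Q\}$ satisfies $\Gamma\succeq\frac12I$, then the projector $\Pi$ onto their span satisfies
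\[
|v_{i_r}^T(I-\Pi)v_{i_s}-wJ_{rs}|\le\theta^{2/3}\quad(r\ne s),\qquad\|\Pi v_{i_r}\|\le\theta^{1/5}.
\]
\end{lemma}
\begin{proof}
We find the distribution by dependent random choice \cite{FS}. Let $d_l=\E_iW_{il}$. If $d_l>0$, let $\nu_l$ be the distribution with density $W_{il}/d_l$ with respect to uniform $i$, and let $\kappa_l$ be the probability that two independent draws from $\nu_l$ are not linked. The hypotheses give $\E_l\,d_l^2\kappa_l\le\beta^3$ and $\E_l\,d_l^2\,1\{d_l\ge\beta/2\}\ge\frac34\beta^2$. So some $l$ has $d_l\ge\beta/2$ and $\kappa_l\le2\beta$. Fix $\nu=\nu_l$ for this $l$. Its density is at most $2D\theta^2/\beta$, so
\begin{equation}\label{sigma}
\|\E_{i\sim\nu}\,v_iv_i^T\|\le\sigma:=2\theta^2/\beta\le2\theta^{1.99}.
\end{equation}
In particular its atoms are at most $2\sigma\le\theta$.

Draw $i_1,\ldots,i_t$ from $\nu$, and write $u_r=v_{i_r}$ and $g_r(l)=\ip{u_r}{\hat v_l}$. Call an event \emph{likely} if its failure probability tends to $0$ with $\beta$. Note that $t\le\theta^{-0.001}$. It is likely that the $i_r$ are distinct and pairwise linked.

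For a pair $e=\{r,s\}$ and a sign $\pm$, define
\[
L_e^\pm=\{l:\pm g_r(l)g_s(l)>0\},\qquad B_e^\pm=\frac DN\sum_{l\in L_e^\pm}\hat v_l\hat v_l^T,\qquad x_e^\pm=\pm u_r^TB_e^\pm u_s.
\]
Also let $B=D\,\E_l\,\hat v_l\hat v_l^T$. All these matrices have norm at most $2$. If $\|X\|\le2$ and $u_s$ is independent of $(u_r,X)$, then (\ref{sigma}) gives $\E(u_r^TXu_s)^2\le8\sigma$. So it is likely that, for all $r\ne s$ and all $e\ne\{r,s\}$,
\begin{equation}\label{cross}
|\ip{u_r}{u_s}|,\quad|u_r^TBu_s|,\quad|u_r^TB_e^\pm u_s|\ \le\ \theta^{0.9}.
\end{equation}
The mean of $D\,\E_l\,g_r(l)^2g_s(l)^2$ is at most $4\sigma$, so it is also likely that
\begin{equation}\label{var}
D\,\E_l\,g_r(l)^2g_s(l)^2\le\theta^{1.9}\qquad(r\ne s).
\end{equation}
Fix a draw with these properties; for other draws take $Q$ empty.

Both signs are available for every pair $e=\{r,s\}$. Indeed, since the pair is linked,
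\[
x_e^++x_e^-=D\,\E_l|g_r(l)g_s(l)|\ge\frac{\psi_{i_ri_s}}{2D\theta^2}\ge\frac{\theta^{0.1}}2,
\]
while $|x_e^+-x_e^-|=|u_r^TBu_s|\le\theta^{0.9}$. Thus $x_e^\pm\ge\theta^{0.1}/5$. Let $L_e$ and $x_e$ correspond to the sign opposite to that of $J_e:=J_{rs}$, with either sign if $J_e=0$. Put $l$ in $Q$ with probability
\[
\pi_l=\frac DN\sum_e\frac{w|J_e|}{x_e}\,1\{l\in L_e\}\ \le\ \rho\,\frac DN,\qquad\rho:=\theta^{0.49}.
\]
It is likely that $Q$ contains no $i_r$. The sum $X_{rs}=\sum_{l\in Q}g_r(l)g_s(l)$ has mean within $\theta^{0.9}$ of $-wJ_{rs}$ by (\ref{cross}), and variance at most $\rho\theta^{1.9}$ by (\ref{var}). So it is likely that $|X_{rs}+wJ_{rs}|\le2\theta^{0.9}$ for all $r\ne s$.

It remains to pass from $X_{rs}$ to the exact projection. Regard $g_r$ as a vector indexed by $Q$. Then
\begin{equation}\label{exact}
u_r^T\Pi u_s=g_r^T\Gamma^{-1}g_s=X_{rs}-g_r^T\Gamma^{-1}(\Gamma-I)g_s.
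\end{equation}
The matrix $S=\sum_l\pi_l\hat v_l\hat v_l^T$ has norm at most $2\rho$, so $\E\|g_r\|^2\le4\rho$. Splitting each coordinate of $(\Gamma-I)g_s$ into its mean and its fluctuation gives
\[
\E\|(\Gamma-I)g_s\|^2\le\sum_l\pi_l\big(\hat v_l^TSu_s-\pi_lg_s(l)\big)^2+\sum_l\pi_l\,g_s(l)^2\,\hat v_l^TS\hat v_l=O(\rho^2).
\]
So it is likely that $\|g_r\|\le\theta^{0.23}$ and $\|(\Gamma-I)g_r\|\le\theta^{0.47}$ for all $r$. If $\Gamma\succeq\frac12I$, the last term of (\ref{exact}) is at most $2\theta^{0.7}$ in absolute value, and $\|\Pi u_r\|^2\le2\theta^{0.46}$. Together with the first bound in (\ref{cross}), this proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:geo}.}
Let $s_0$ be an integer with $1.02^{s_0}\epsilon/3>1$, and let $\eta=\epsilon/(2400\cdot8^{s_0})$. Put
\[
\mu=n^{-\epsilon},\quad\alpha=n^{-\eta^3},\quad\zeta=\alpha^{1/8},\quad H=\lfloor\alpha^{-1/4}\rfloor,\quad c=\eta^3/10.
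\]
Call a nonempty set $U$ of $N$ columns \emph{deficient} if the eigenvalues $\chi_i$ of its Gram matrix $G$ satisfy $\sum_i(1-\chi_i)_+^2\ge\alpha N$. Then $N\ge\alpha/\mu^2$, because $\|G-I\|_F\le\mu N$. By (\ref{red}), any $\min(n,2m)$ columns form a deficient set, and we start with such a set.

\medskip\noindent\emph{Step 1: removing large eigenvalues.}
Let $\Sigma=\sum_{i\in U}a_ia_i^T$. For $j\ge1$, let $\tau_jN$ be the sum of its eigenvalues in $(n^{j\eta},n^{(j+1)\eta}]$. Let $j^*$ be the largest $j\ge1$ with $\tau_j\ge n^{-j\eta^2/2}$, or $0$ if there is none. Put $K=n^{j^*\eta}$ and $\tau=n^{-j^*\eta^2/2}$. Since $j^*\le1/\eta$, we have $\tau\ge n^{-\eta/2}$.

The eigenvalues above $Kn^\eta$ sum to at most $2\tau n^{-\eta^2/2}N$. Let $\Pi^*$ project onto their eigenspace, and let
\[
U_1=\{i\in U:\|\Pi^*a_i\|^2\le n^{-\eta^2/4}\},\qquad\mbox{so that}\quad|U\setminus U_1|\le2\tau n^{-\eta^2/4}N.
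\]
Let $V_0$ contain each index of $U_1$ independently with probability $\pi=n^{-2\eta}/K$. Since $K\le1+\mu N\le2\mu N$, we have $\pi N\ge n^{\epsilon/2}$. The following hold with probability $1-O(n^{-4})$.

First, $1\le|V_0|\le2\pi N$. Second, by Lemma \ref{lem:sample}(a),
\begin{equation}\label{Lam}
\Big\|\sum_{i\in U_1}a_i^{V_0}(a_i^{V_0})^T\Big\|\le\Lambda:=CKn^{2\eta}\log n.
\end{equation}
Third, the Gram matrix of $V_0$ is at least $(1-o(1))I$. To see this, apply Lemma \ref{lem:sample}(b) to the vectors $(I-\Pi^*)a_i$, $i\in U_1$, with norm bound $Kn^\eta$ and $\xi=2n^{-\eta^2/4}$, and note that projection decreases a Gram matrix. The third fact gives statement (2) for $P=V_0$.

\medskip\noindent\emph{Step 2: the sets $V_q$.}
This step is in the spirit of the iterative peeling of \cite{KKMR}. For $q<H$ put
\[
V_{q+1}=V_q\cup\{j\le n:\|\Pi_{V_q}a_j\|>\zeta\}.
\]
Suppose that $|V_{q+1}|>(1+1/H)|V_q|$ for some $q$, and take the first such $q$. Choose $Y\subseteq V_{q+1}\setminus V_q$ with $|Y|=\lceil|V_q|/H\rceil$. We claim that $V_q\cup Y$ is deficient.

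The Gram matrix $G_Y$ of $\{a_j^{V_q}:j\in Y\}$ has diagonal at most $1-\zeta^2$. So its eigenvalues satisfy $\sum(1-\chi_i)_+^2\ge\zeta^4|Y|$. Each $x\in R^Y$ extends linearly to a vector $\tilde x$ on $V_q\cup Y$ with $\|A\tilde x\|^2=x^TG_Yx$ and $\|\tilde x\|\ge\|x\|$. By the min-max principle, the $i$-th smallest eigenvalue of the Gram matrix of $V_q\cup Y$ is at most that of $G_Y$. The claim follows from $\zeta^4/(2H)\ge\alpha$.

The new deficient set has at most $6|V_0|\le N/2$ elements. We take it as $U$ and return to Step 1. This happens at most $\log_2n$ times. So we may assume from now on that $|V_H|\le3|V_0|\le6\pi N$.

\medskip\noindent\emph{Step 3: a spread family.}
Put $v_i=a_i^{V_0}$ for $i\in U_1\setminus V_H$, and $v_i=0$ for the other $i\in U$. The number $N_0$ of zero vectors is both $o(\tau N)$ and $o(\alpha N)$. Let $G'$ be the Gram matrix of $(v_i)_{i\in U}$. We have
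\[
\tr(\Pi_{V_0}\Sigma)\le2n^{-\eta^2/2}N+|V_0|Kn^\eta=o(\alpha N),
\]
and therefore $N-\tr G'=o(\alpha N)$. We claim that
\begin{equation}\label{frob}
\|G'-I\|_F^2\ge\max(\alpha,\,Kn^{-\eta})\,N.
\end{equation}
The ordered eigenvalues of $G'$ are at most those of $G$. This gives the bound $\alpha N$, which settles the case $j^*=0$.

Let $j^*\ge1$. Consider the eigenspace of $\Sigma$ for the interval $(K,Kn^\eta]$, and let $\Pi'$ project onto its subspace orthogonal to the columns in $V_0$. Then $\Pi'$ has rank $d\le\tau_{j^*}N/K$, and
\[
\sum_{i\in U}\|\Pi'v_i\|^2\ge\tau_{j^*}N-|V_0|Kn^\eta-N_0\ge\tau_{j^*}N/2.
\]
So the $d$ largest eigenvalues of $G'$ sum to at least $\tau_{j^*}N/2$. By the Cauchy--Schwarz inequality, $\|G'-I\|_F^2\ge(\tau_{j^*}N/4)^2/d\ge\tau KN/16$. This proves (\ref{frob}).

Large entries cannot account for (\ref{frob}). Put $\theta_0=\mu^{1/3}$, $S_i=\{j:|G'_{ij}|>\theta_0\}$ and $m_i=\sum_{j\in S_i}(G'_{ij})^2$. The Gram matrix of $\{v_j:j\in S_i\}$ is dominated by that of the original columns, whose norm is at most $1+\mu|S_i|$. Hence
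\[
m_i\le1+\mu|S_i|\le1+\mu m_i/\theta_0^2,\qquad\mbox{so}\quad m_i\le1+2\theta_0.
\]
The squares of the remaining entries of $G'$ thus sum to at least
\[
\|G'\|_F^2-(1+2\theta_0)N=\|G'-I\|_F^2-2(N-\tr G')-2\theta_0N\ge\tfrac12Kn^{-\eta}N.
\]
With (\ref{Lam}), this shows that $(v_i)$ is $(D,\theta_0,\beta_0)$-spread for $D=N/\Lambda$ and $\beta_0=n^{-4\eta}$.

\medskip\noindent\emph{Step 4: iteration.}
Start with $P=V_0$. While the family is not clustered, apply Lemma \ref{lem:spread}, add $Q$ to $P$, and replace the family by $(v_i')$. After $s$ successful rounds the parameters are $\theta=\theta_0^{1.02^s}$ and $\beta=\beta_0^{8^s}$. Our choice of $\eta$ ensures $\theta\le\beta^{200}$ for $s\le s_0$. Now (\ref{spread}) forces $\beta\le D\theta^2\le n\theta^2$, and hence $\theta\ge1/n$. So the family becomes clustered after fewer than $s_0$ rounds. We then apply Lemma \ref{lem:wire} and add its set $Q$ to $P$.

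We check by induction that these additions preserve statement (2) and the bound
\begin{equation}\label{inv}
\|\Pi_{V_q\cup P}\,a_j\|\le2\zeta\qquad(0\le q<H,\ j\notin V_{q+1}\cup P).
\end{equation}
Initially (\ref{inv}) holds with $\zeta$ in place of $2\zeta$. Fix a round and a level $q$. The indices $l$ eligible for $Q$ lie outside $V_H\cup P$. By (\ref{inv}), the vectors $a_j^{V_q\cup P}$ with $j\notin V_{q+1}\cup P$ have Gram matrix entrywise within $\xi=5\zeta^2$ of $I$. The eligible ones inherit the norm bound $\Lambda$ from (\ref{Lam}), and they are sampled with probability at most $\beta_0^4/\Lambda\le\xi^2/\Lambda$.

Apply Lemma \ref{lem:sample}(b) to the eligible vectors, and (c) with $x=a_j^{V_q\cup P}$ to those with $l\ne j$. Outside an event of probability $O(n^{-2})$, the conclusions hold for all $q$ and $j$. Then the sampled vectors have Gram matrix at least $(1-o(1))I$, and for $j\notin Q$ the square of the left side of (\ref{inv}) grows by $O(\zeta^4\log n)$. There are at most $s_0$ rounds, so (\ref{inv}) persists.

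The case $q=0$ shows that statement (2) persists, that the nonzero $v_i$ keep squared norm at least $\frac12$, and that $\Gamma\succeq\frac12I$ in Lemma \ref{lem:wire}. That lemma now gives statement (1), and (\ref{inv}) gives (3). Since $\beta^7/800$ is much larger than $n^{-2}$, the whole run succeeds with probability $n^{-O(1)}$. The conclusions can be checked in polynomial time, so we repeat until they hold. $\Box$

\medskip\noindent{\bf Remark 1}\, Steps 1--3 replace a bound on $\|A\|$, which fails, for example, for many incoherent matrices with nonnegative entries. The iteration in Step 4 is needed for sparse matrices, where most pairs of columns have no common neighbor.

\section{The $L_2$-$L_p$ problem is NP-hard for every incoherent matrix}

We reduce from the independent set problem. For a graph $\mathcal G$ on $\{1,\ldots,t\}$, let $\ind(\mathcal G)$ be the size of a largest independent set.

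\begin{theorem}\label{thm:np}
Fix $0\le p<1$, $\lambda>0$, $\epsilon$ and $\gamma$. There are a constant $c'>0$ and a randomized algorithm, running in expected polynomial time, that does the following. Its input is any matrix $A$ satisfying (\ref{red}) and (\ref{coh}), a graph $\mathcal G$ with $t\le n^{c'}$ vertices, and an integer $\kappa\le t$. Its output is a rational vector $b$ and a rational number $f^*$ such that
\[
\min_xf_p(x)\le f^*\quad\Longleftrightarrow\quad\ind(\mathcal G)\ge\kappa.
\]
\end{theorem}

Multiplying $b$ by $s$ and $\lambda$ by $s^{2-p}$ multiplies the optimal value by $s^2$. Multiplying $A$ by a scalar amounts to changing $\lambda$. We may therefore take $\lambda=1/(1-p)$ and, after halving $\epsilon$, assume that $\|a_j\|\le1$. The square root of the optimal value is $1$-Lipschitz in $b$, so we may construct a real vector $b$ and round it at the end.

We begin with a lemma in one variable. It provides a switch with two positions of equal cost.

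\begin{lemma}\label{lem:scalar}
There is $c_p>0$ such that, for all real $z$,
\[
\varphi(z):=z^2-\frac{2-p}{1-p}\,z+\frac{|z|^p}{1-p}\ \ge\ c_p\min\{z^2,(z-1)^2\}.
\]
Moreover, $\varphi(0)=\varphi(1)=0$.
\end{lemma}
\begin{proof}
For $p=0$ we have $\varphi(z)=(z-1)^2$ when $z\ne0$. Let $p>0$. For $z<0$ we have $\varphi(z)\ge z^2$. For $z>0$, the weighted arithmetic-geometric mean inequality gives $(1-p)z^2+z^p\ge(2-p)z$, with equality only at $z=1$. Finally, $\varphi''(1)=2-p>0$, $\varphi(z)/z^2\to\infty$ as $z\to0$, and $\varphi(z)/z^2\to1$ as $z\to\infty$.
\end{proof}

Given a set $P$ and a vector $b_0$ orthogonal to its columns, define the \emph{reduced objective}
\[
F(y)=\Big\|\sum_{j\notin P}y_ja_j^P-b_0\Big\|^2+\lambda\|y\|_p^p.
\]
The next lemma encodes a graph in $F$.

\begin{lemma}\label{lem:graph}
Let $J$ be the adjacency matrix of $\mathcal G$, let $T=\{i_1,\ldots,i_t\}$ be disjoint from $P$, and put $u_r=a_{i_r}^P$. Suppose that
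\[
\tfrac12\le\|u_r\|^2\le2,\qquad|\ip{u_r}{u_s}-wJ_{rs}|\le w\epsilon'\quad(r\ne s),\qquad t^4(w+\epsilon')=o(1).
\]
Put $y_r^*=\|u_r\|^{-2/(2-p)}\in[\frac12,2]$. One can compute a combination $b_0$ of $u_1,\ldots,u_t$, with coefficients $O(1)$, for which $F^*:=\|b_0\|^2-\frac w2\ind(\mathcal G)$ has two properties.
\begin{description}
\item{(1)} Some $y$ supported on $T$ has $F(y)\le F^*+o(w)$.
\item{(2)} Let $y$ be supported on $T$, and write $y_{i_r}/y_r^*=z_r+e_r$, where $z_r$ is a nearest point of $\{0,1\}$. Then $F(y)\ge F^*-o(w)+\frac{c_p}4\|e\|^2$.
\end{description}
\end{lemma}
\begin{proof}
Define $b_0$ in the span of the $u_r$ by
\[
2y_r^*\ip{u_r}{b_0}=\frac{2-p}{1-p}(y_r^*)^p+\frac w2.
\]
The Gram matrix of the $u_r$ has off-diagonal absolute row sums $o(1)$, so the coefficients of $b_0$ are $O(1)$. For $y$ supported on $T$, expanding the square gives
\[
F(y)=\|b_0\|^2+\sum_r(y_r^*)^p\varphi(z_r+e_r)+w\,\Phi(z+e),
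\]
where
\[
\Phi(z)=\sum_{r\ne s}\frac{\ip{u_r}{u_s}}{w}\,y_r^*y_s^*z_rz_s-\frac12\sum_rz_r.
\]
On $\{0,1\}^t$, up to a total error $4t^2\epsilon'$, the function $\Phi$ gains $\frac12$ for each chosen vertex and pays at least $\frac12$ for each edge with both ends chosen. Its minimum there is thus $-\frac12\ind(\mathcal G)+o(1)$, which proves (1).

By Lemma \ref{lem:scalar}, the sum involving $\varphi$ is at least $\frac{c_p}2\|e\|^2$. Also $|\Phi(z+e)-\Phi(z)|=O(t^2)(\|e\|+\|e\|^2)$. Since
\[
\tfrac{c_p}4\|e\|^2-O(wt^2)(\|e\|+\|e\|^2)\ge-O(w^2t^4)=-o(w),
\]
statement (2) follows.
\end{proof}

Note that $F(0)=\|b_0\|^2=O(t)$. Our last lemma shows that large coefficients on $P$ turn (\ref{pp}) into the reduced problem.

\begin{lemma}\label{lem:pin}
Let $A$ satisfy (\ref{coh}) with $\|a_j\|\le1$. Let $P=\{l_1,\ldots,l_k\}$ be ordered as in Theorem \ref{thm:geo}(2), and let $b_0$ be orthogonal to its columns, with $\|b_0\|^2\le n$. One can compute positive integers $M_s$ of polynomial bit length such that, for $b=b_0+\sum_sM_sa_{l_s}$,
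\begin{equation}\label{pin}
\Big|\min_xf_p(x)-\lambda\sum_sM_s^p-\min_yF(y)\Big|\le n^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
Take $M_s=L^{2(k+1-s)}$, where $\log_2L$ is a sufficiently large polynomial in the bit length of $A$.

\emph{The case $p=0$.} Let $S$ be the support of a minimizer. A column outside the span of $S$ has distance at least $1/L$ from that span, because the squared distance is a ratio of Gram determinants. Suppose that some $a_{l_s}$ is outside it, and take the first such $s$. Then the distance from $b$ to the span is at least $M_s/L-2M_s/L^2-\sqrt n$. This contradicts $\min f_p\le k+n$.

So the span of $S$ contains the $k$ independent columns of $P$. It therefore equals the span of $P\cup S'$ for some $S'$ with $k+|S'|\le|S|$. Hence $\min f_p\ge k+\min F$. The reverse inequality follows by adding $P$ to the support of a minimizer of $F$.

\emph{The case $p>0$.} Write $x_{l_s}=M_s+h_{l_s}$, and $x_j=h_j$ for $j\notin P$. Then $f_p(x)-\lambda\sum_sM_s^p$ equals
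\begin{equation}\label{Delta}
\Delta(h)=\|Ah-b_0\|^2+\lambda\sum_{j\notin P}|h_j|^p+\lambda\sum_s\big(|M_s+h_{l_s}|^p-M_s^p\big).
\end{equation}
For $M>0$ and real $u$ we use the elementary bounds
\begin{equation}\label{elem}
\big||M+u|^p-M^p\big|\le M^{p-1}|u|,\qquad|M+u|^p-M^p\ge\max\{-|u|^p,\ |u|^p-2M^p\}.
\end{equation}

Consider the component of $a_{l_s}$ orthogonal to its predecessors. Its inner product with $a_{l_s}$ is at least $0.9$, and its inner product with any other column is at most $0.3$ in absolute value. Pairing it with $Ah$ gives
\[
|h_{l_s}|\le R_s/3,\qquad\mbox{where}\quad R_s=4\|Ah\|+\sum_{j\notin\{l_1,\ldots,l_s\}}|h_j|.
\]
Put $\bar R=R_k$. Since $R_{s-1}=R_s+|h_{l_s}|$, we have $\bar R\le R_s\le2^k\bar R$ for all $s$.

Assume that $\bar R>0$. Let $s^*$ be the first index with $M_{s^*}<L\bar R$, or $k$ if there is none. Then $M_s\ge L\bar R$ for $s<s^*$, and $M_s\le\bar R/L$ for $s>s^*$. Apply the three bounds in (\ref{elem}) for $s<s^*$, $s=s^*$ and $s>s^*$ respectively. By subadditivity of $u\mapsto u^p$,
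\[
\Delta(h)\ge\|Ah-b_0\|^2-\lambda(4\|Ah\|)^p+\lambda\big(1-3^{-p}-k2^kL^{p-1}-2kL^{-p}\big)\bar R^p.
\]
At a minimizer, $\Delta(h)\le\Delta(0)\le n$. Hence $\bar R\le n^{O(1)}$, and by (\ref{elem}) the last term of (\ref{Delta}) has absolute value at most $n^{-2}$. The first two terms of (\ref{Delta}) add up to at least $\min F$, as one sees by applying $I-\Pi_P$ to $Ah-b_0$.

Conversely, extend a minimizer $y$ of $F$ to the vector $h$ with $Ah=\sum_{j\notin P}y_ja_j^P$. Again $\bar R\le n^{O(1)}$, so $\Delta(h)\le\min F+n^{-2}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:np}.}
Apply Theorem \ref{thm:geo} to the adjacency matrix of $\mathcal G$, and take $c'$ small compared with $c$. Let $T$ and $b_0$ be as in Lemma \ref{lem:graph}, and $b$ as in Lemma \ref{lem:pin}. We show that every minimizer $y$ of $F$ is supported on $T$. We know that $\|y\|_p^p=O(t)$. By Theorem \ref{thm:geo}(3) with $q=0$,
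\begin{equation}\label{out}
|\ip{a_j^P}{u_r}|\le n^{-\epsilon}+\|\Pi_Pa_{i_r}\|\le2n^{-c}\qquad(j\notin T).
\end{equation}

Suppose that $p>0$. Then $\|y\|_1=O(t^{1/p})$. Let $y_T$ be $y$ with its entries outside $T$ set to zero. Expanding the square and using (\ref{out}),
\[
F(y)-F(y_T)\ge\sum_{j\notin T\cup P}\big(\lambda|y_j|^p-O(n^{-c}t^{1/p})|y_j|\big).
\]
For $c'<cp/2$, every term with $y_j\ne0$ is positive. So $y=y_T$.

Suppose that $p=0$. The support $S$ of $y$ has $O(t)<H$ elements, so it misses $V_{q+1}\setminus V_q$ for some $q<H$. Put $\Pi'=\Pi_{V_q\cup P}$. Let $\varrho$ be the residual of the least squares fit of $b_0$ by $\{a_j^P:j\in S\cap T\}$. It is a combination of the $u_r$ whose coefficients have $L_1$ norm $O(t)$. Theorem \ref{thm:geo}(3) gives $\|\Pi'\varrho\|=O(tn^{-c})$.

Every $j\in S\setminus V_q$ lies outside $V_{q+1}\cup P$. By the same statement, the vectors $(I-\Pi')a_j$ for these $j$ have Gram matrix at least $\frac12I$. Their inner products with $\varrho$ are $O(tn^{-c})$, because $\ip{a_j}{\varrho}$ vanishes for $j\in S\cap T$ and is controlled by (\ref{out}) otherwise. Therefore
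\[
\|\Pi_{V_q\cup P\cup S}\,\varrho\|^2=O(t^3n^{-2c})<1.
\]
So all the columns of $S\setminus T$ together reduce the squared residual by less than $1$, while each of them costs $\lambda=1$. Hence $S\subseteq T$.

In both cases Lemma \ref{lem:graph} gives $\min F=F^*+o(w)$. Since $w\ge1/n$, Lemma \ref{lem:pin} yields
\begin{equation}\label{value}
\min_xf_p(x)=\lambda\sum_sM_s^p+\|b_0\|^2-\frac w2\ind(\mathcal G)+o(w).
\end{equation}
Take for $f^*$ a rational number within $w/100$ of $\lambda\sum_sM_s^p+\|b_0\|^2-\frac w2(\kappa-\frac12)$. $\Box$

\medskip
The numbers $M_s$ above are exponentially large. Under the restricted isometry property, polynomial numbers suffice, and no coherence bound of the form (\ref{coh}) is needed.

\begin{theorem}\label{thm:strong}
Fix $0\le p<1$, $\lambda>0$ and $\gamma$. There is $\delta=\delta(p,\gamma)>0$ such that the conclusion of Theorem \ref{thm:np} holds for graphs with $t\le m^{1/2500}$ vertices and for every $A$ that satisfies (\ref{red}) and (\ref{rip}) with $k=\lceil m^{0.999}\rceil$. Moreover, $f^*$ and the entries of $b$ have numerators and a common denominator of magnitude $m^{O(1)}$, and $|\min f_p-f^*|\ge m^{-O(1)}$.
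\end{theorem}
\begin{proof}
We take $\delta\le\gamma/20$ and $\lambda=1/(1-p)$. We use the standard consequence of (\ref{rip}) that $|\ip{Ax}{Ax'}-\ip{x}{x'}|\le\delta\|x\|\|x'\|$ when the two supports together have at most $k$ elements.

\emph{The pattern.} Let $U$ consist of $N=\min(n,2m)$ columns, with Gram matrix $G$. Put $v_i=a_i$, $D=k/2$, $\theta=2/\sqrt k$ and $\beta=m^{-1/250}$. Then $\theta\le\beta^{100}$. Splitting $U$ into sets of size at most $k$ gives $\|G\|\le2N/k$.

For any column $a_i$ and any set $S$ of at most $k$ indices,
\begin{equation}\label{row}
\sum_{j\in S}\ip{a_i}{a_j}^2\le(1+\delta)^2.
\end{equation}
So each row of $G$ has fewer than $k$ entries above $\theta$ in absolute value, and their squares sum to at most $(1+\delta)^2$. On the other hand, $\|G\|_F^2\ge(\tr G)^2/m\ge(1+\gamma)(1-\delta)^2N$. The squares of the other entries thus sum to at least $\gamma N/2$, and the family is $(D,\theta,\beta)$-spread. It is clustered, because $D\theta^{2.1}=2\theta^{0.1}\le\beta^3$.

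Apply Lemma \ref{lem:wire} to the adjacency matrix, and put $P=Q$. With probability $1-o(1)$ we have $|P|\le k/4$, and then $\Gamma\succeq\frac12I$ by (\ref{rip}). So Lemma \ref{lem:graph} applies, with $w\ge1/m$.

Call two columns close if their inner product exceeds $\theta^{0.1}$ in absolute value. By (\ref{row}), each column of $A$ is close to at most $2\theta^{-0.2}$ columns. The distribution of the $i_r$ has atoms at most $\theta$, so with probability $1-o(1)$ no column is close to two columns of $T$. Since $\|\Pi_Pa_{i_r}\|\le\theta^{1/5}$, we obtain
\begin{equation}\label{out2}
\sum_r|\ip{a_j^P}{u_r}|\le2\delta\qquad(j\notin T).
\end{equation}
We repeat the sampling until $|P|\le k/4$, (\ref{out2}) and the conclusions of Lemma \ref{lem:wire} hold.

\emph{The columns outside $T$.} Let $k'=\lfloor k/2\rfloor$. Every vector $\omega$ indexed outside $P$ satisfies
\begin{equation}\label{low}
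\Big\|\sum_j\omega_ja_j^P\Big\|^2\ge(1-4\delta)\|\omega\|^2-\|\omega\|_1^2/k'.
\end{equation}
To see this, write the sum as $Ax$, where $x$ extends $\omega$. Split the indices into $P$ and blocks of size $k'$ in decreasing order of $|\omega_j|$. Then $\|Ax\|^2\ge\|x\|^2-\delta(\sum_B\|x_B\|)^2$, and the sum over the blocks is at most $\sqrt2\|x\|+\|\omega\|_1/\sqrt{k'}$.

Let $y$ minimize $F$, let $y'=y-y_T$, and put $X=\|y'\|^2+\|y'\|_p^p$. Then $\|y'\|_1\le X$. Since $\|y'\|_p^p=O(t)$, the Cauchy--Schwarz inequality also gives $\|y'\|_1^2=O(tX)$. With $z$ and $e$ as in Lemma \ref{lem:graph}, put
\[
\varrho=\sum_ry_r^*z_ru_r-b_0,\qquad u=\sum_ry_r^*e_ru_r,\qquad v=\sum_jy_j'a_j^P.
\]
Then
\[
F(y)-F(y_T)=2\ip{v}{\varrho}+\|u+v\|^2-\|u\|^2+\lambda\|y'\|_p^p.
\]
The coefficients of $\varrho$ are $O(1)$, so (\ref{out2}) gives $|\ip{v}{\varrho}|=O(\delta X)$, with a constant depending only on $p$. Bound $\|u+v\|^2$ from below by (\ref{low}) and $\|u\|^2$ from above by (\ref{rip}). This gives
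\[
F(y)-F(y_T)\ge\big(1-O(\delta+t/k)\big)X-O(\delta+t/k)\|e\|^2\ge-\tfrac{c_p}4\|e\|^2
\]
if $\delta$ is small enough. By Lemma \ref{lem:graph}, $\min F=F^*+o(w)$.

\emph{The coefficients on $P$.} If $P$ is empty, there is nothing more to prove. Otherwise take $b=b_0+M\sum_{l\in P}a_l$, where $M$ is a large fixed power of $m$. Define $h$ and $\Delta$ as in (\ref{Delta}), with all $M_s=M$.

If $p=0$, a minimizer has at most $|P|+O(t)$ nonzero entries. So $\|h\|_0\le k$, and (\ref{rip}) gives $\|h\|=O(\sqrt m)<M$. Every column of $P$ is thus used, and $\min f_p=|P|+\min F$.

Let $p>0$. For any $h$, let $S$ index its $|P|$ largest entries in absolute value. Split the other indices into blocks of size $|P|$ in decreasing order, and pair $Ah_S$ with $Ah$. This gives
\[
(1-\delta)\|h_S\|\le\sqrt{1+\delta}\,\|Ah\|+\delta\|h\|_1/\sqrt{|P|}.
\]
Hence either $\|h_S\|_1\le3\sqrt m\|Ah\|$ or $\|h_S\|_1\le\frac14\|h_{S^c}\|_1$. The ratio $|u|^p/|u|$ decreases in $|u|$, so the second case implies $\|h_S\|_p^p\le\frac14\|h_{S^c}\|_p^p$, as in \cite{GN}. In both cases
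\begin{equation}\label{nsp}
\|h_P\|_p^p\le\tfrac14\|h_{P^c}\|_p^p+m\,(3\sqrt m\|Ah\|)^p.
\end{equation}
By (\ref{elem}) and (\ref{nsp}),
\[
\Delta(h)\ge\|Ah-b_0\|^2+\tfrac34\lambda\|h_{P^c}\|_p^p-\lambda m\,(3\sqrt m\|Ah\|)^p.
\]
At a minimizer $\Delta(h)=O(t)$. So $\|Ah\|$, and then $\|h\|_1$, are bounded by a power of $m$ that does not depend on $M$. By (\ref{nsp}), the same holds for the extension of a minimizer of $F$ used in Lemma \ref{lem:pin}. For both vectors, the last term of (\ref{Delta}) is at most $\lambda M^{p-1}\|h\|_1\le m^{-2}$ in absolute value.

Thus (\ref{value}) holds for all $p$. Every quantity in it is at most $m^{O(1)}$, and $w\ge1/m$. Rounding $b$ and $f^*$ to a grid of mesh $m^{-O(1)}$ completes the proof.
\end{proof}

\section{Consequences for standard matrices}

By a \emph{family} we mean a sequence $A_1,A_2,\ldots$ of rational matrices, where $A_d$ has at least $d$ rows and has bit length polynomial in $d$. The problem for the family is to decide, given $d$ in unary, $b$ and $f^*$, whether the optimal value of (\ref{pp}) with $A=A_d$ is at most $f^*$.

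\begin{corollary}\label{cor}
Fix $0\le p<1$ and $\lambda>0$. Take any family that satisfies, with fixed constants, the hypotheses of Theorem \ref{thm:np} or those of Theorem \ref{thm:strong}.
\begin{description}
\item{(1)} The problem for the family has no polynomial-size circuits unless $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\item{(2)} If $A_d$ can be constructed in time polynomial in $d$, the problem has no polynomial-time algorithm unless $\mathrm{NP}=\mathrm{ZPP}$.
\item{(3)} Under the hypotheses of Theorem \ref{thm:strong}, the same statements exclude a fully polynomial-time approximation scheme.
\item{(4)} Statements (1) and (2) also hold for best subset selection, that is, for deciding whether some $x$ has $\|x\|_0\le s$ and $\|A_dx-b\|^2\le\sigma$, where $b$, $s$ and $\sigma$ are given.
\end{description}
\end{corollary}
\begin{proof}
For a graph with $t$ vertices, take $d$ to be a large fixed power of $t$ and run the reduction on $A_d$. The reduction never errs, which gives (2). For (1), supply $A_d$ as advice, and use the fact that randomized polynomial time with advice is contained in $\mathrm{P/poly}$. In Theorem \ref{thm:strong} the relative gap is $m^{-O(1)}$, which gives (3). For (4), note that $\min f_0\le f^*$ exactly when some pair $(s,\sigma)=(s,f^*-\lambda s)$ with $0\le s\le n$ is feasible.
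\end{proof}

Statement (1) allows any amount of computation on $A_d$ before $b$ is revealed, provided that the result has polynomial size.

\medskip\noindent{\bf Example 4.1}\, Let $m$ be a power of $4$, and let $\mathcal H_m$ be the Walsh--Hadamard matrix. The dictionary $A=(I,\ \mathcal H_m/\sqrt m)$ has $n=2m$ and coherence $m^{-1/2}$. So it is NP-hard to find the best approximation of a given signal by a given number of spikes and Walsh functions. The same holds for the union of the spike and discrete cosine bases, stored to sufficient precision.

\medskip\noindent{\bf Example 4.2}\, Let $(1+\gamma)m\le n\le m^{O(1)}$. Normalized matrices with independent Gaussian or sign entries satisfy (\ref{rip}) with $k=m/\log^{O(1)}m$ with high probability \cite{BDDW}. So do normalized random sets of rows of a Hadamard or discrete cosine matrix \cite{RV}. Rounding the entries to $O(\log m)$ bits preserves this. Hence (\ref{pp}) is strongly NP-hard for a typical draw from each of these ensembles.

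\medskip
Neither hypothesis of Theorem \ref{thm:np} can be dropped. Without (\ref{red}), we may take $A=I$, and the problem separates. As for (\ref{coh}), let $A$ be block diagonal with blocks $(I,\ \mathcal H_s/\sqrt s)$. It has $n=2m$ and coherence $s^{-1/2}$, and for $p=0$ enumeration solves (\ref{pp}) in $4^s$ times polynomial time. A coherence bound of $n^{-o(1)}$ is therefore compatible with running time $2^{n^{o(1)}}$.

Our results concern global optimization to high accuracy for the worst $b$. The exponents $c$ and $c'$ are very small, and we have not tried to improve them. We do not prove hardness of approximation within a constant factor, and we do not treat the equality-constrained problem. Nor is there any conflict with the recovery guarantees for these matrices, which show that a sufficiently sparse signal can be estimated well without solving (\ref{pp}). What we have shown is that the standard conditions for those guarantees, together with under-determination, already force the computation of the bridge estimator to be hard.

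\end{document}
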